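# Restricted isometry of Fourier matrices with $s(\log N+\log^2 s)$ rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(s(\log N+\log^2 s))$ random rows of the $N\times N$ discrete Fourier matrix have the restricted isometry property of order $s$. For $s\le\exp(\sqrt{\log N})$ this is the conjectured bound $O(s\log N)$, which no matrix can beat. The best previous bound in this range was $O(s\log s\log N)$. The same theorem holds for universal sampling discretization of trigonometric polynomials with any $N$ frequencies, in any dimension. It gives the sharp order of sampling recovery on Temlyakov's classes $\mathbf A^r_\beta$ in high dimension. The main new tool is a sharpening of Rudin's and Chang's inequalities in terms of Freiman rank.

## 1. Results

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\chi_a(z)=e^{2\pi i a\cdot z}$. We consider two settings.

- **(D)** $d=1$, $Q=\mathbb Z\cap(-N/2,N/2]$, and $\mu$ is uniform on $\{0,1/N,\dots,(N-1)/N\}$.
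- **(T)** $Q\subset\mathbb Z^d$ is any set of $N$ frequencies, and $\mu$ is Haar measure on $\mathbb T^d$.

Let $\Sigma_s$ be the set of polynomials $\sum_{a\in Q}x_a\chi_a$ with at most $s$ nonzero coefficients. We ask how many points are needed to have

$$
(1-\varepsilon)\|f\|_2^2\le\frac1m\sum_{i=1}^m|f(z_i)|^2\le(1+\varepsilon)\|f\|_2^2\qquad\text{for all }f\in\Sigma_s. \tag{1}
$$

In (D), this is the restricted isometry property of a partial Fourier matrix. In (T), it is the universal sampling discretization on which the recovery theorems of Dai and Temlyakov [DT] and Temlyakov [T] rest.

### Previous results

For fixed $\varepsilon$, the following numbers of random rows were known to suffice, up to constants.

| Source | Rows |
|---|---|
| Candès–Tao [CT] | $s\log^6N$ |
| Rudelson–Vershynin [RV] | $s\log^2s\,\log(s\log N)\log N$ |
| Cheraghchi–Guruswami–Velingker [CGV] | $s\log^3s\log N$ |
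| Bourgain [Bo] | $s\log s\log^2N$ |
| Haviv–Regev [HR] | $s\log^2s\log N$ |
| Burstein–Iosevich–Krause [BIK] | $s\log s\log(eN/s)$ |

Every matrix with the restricted isometry property of order $s\ge2$ and constant $1/2$ has

$$m\ge cs\log(eN/s) \tag{2}$$

rows [FR, Chapter 10]. The conjectured answer for the Fourier matrix is $s\log N$; see [RV] and [Ba, Open Problem 6.1].

The bounds in the table also apply to the Walsh matrix. For that matrix, Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] showed that $cs\log s\log(N/s)$ random rows are necessary when $\min(s,N/s)\ge\log^CN$. Further progress must therefore use the arithmetic of the frequencies.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. In setting (D) or (T), let $s\ge 1$, $0<\varepsilon,\delta\le1/2$, and

$$
m\ge C\,\frac{\log^2(1/\varepsilon)}{\varepsilon^2}\;s\Big(\log\frac N\delta+\log^2\frac s\varepsilon\Big).
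$$

Then independent points $z_1,\dots,z_m$ with law $\mu$ satisfy (1) with probability at least $1-\delta$.

There is no arithmetic condition on $N$. For fixed $\varepsilon$, the theorem improves the order of [BIK] whenever $s\to\infty$ and $s=N^{o(1)}$. Together with (2) it gives the following.

**Corollary 2.** Let $2\le s\le\exp(\sqrt{\log N})$ and $\varepsilon=1/2$. In both settings, the least number of points satisfying (1) is of order $s\log N$, and random points attain this order.

Thus, in this range, $\ell_1$ minimization and the greedy algorithm of [T] need only as many Fourier samples as Gaussian measurements, up to a constant.

Next let $I_j=\{a\in\mathbb Z^d:\lfloor2^{j-1}\rfloor\le\|a\|_\infty<2^j\}$. The class $\mathbf A^r_\beta$ of [T] consists of the functions $\sum x_a\chi_a$ with $(\sum_{a\in I_j}|x_a|^\beta)^{1/\beta}\le2^{-rj}$ for all $j\ge0$. Let $\varrho_m^o$ denote the least worst-case error of recovery from $m$ function values.

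**Corollary 3.** Let $r>0$, $0<\beta\le1$ and $3\le d\le m\le e^{\sqrt d}$. With constants depending only on $r$ and $\beta$,

$$\varrho_m^o(\mathbf A^r_\beta,L_2(\mathbb T^d))\asymp(d/m)^{1/\beta-1/2}.$$

Corollary 2 fails for general bounded orthonormal systems, even with optimally chosen points.

**Proposition 4.** Let $N$ be a large power of $4$, and let $s$ be a power of $2$ with $\log^CN\le s\le N^{1/3}$. There is a real $N\times N$ Hadamard matrix in which every set of at most $cs\log s\log N$ rows annihilates a nonzero $s$-sparse vector.

**What remains open.** We do not prove the conjecture when $\log s$ is much larger than $\sqrt{\log N}$. For $s=N^c$ with $0<c<1$, our bound has the same order as that of [BIK]. In particular, we do not close the logarithmic gap in [T] for fixed $d$ and $m\to\infty$.

### Method

The difficult polynomials are those with much of their energy on a small set. We show that the responsible frequencies have small Freiman rank. Only a basis for them needs to be specified, at a price of $\log N$ per element. The price of their pattern of additive relations does not depend on $N$.

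Counting sets by Freiman type and dimension follows Green [G], and passing to a small model follows an idea of Ruzsa. The final chaining argument builds on [Bo], [HR] and [BIK].

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. In both settings, $\int$, $\|\cdot\|_p$ and Fourier coefficients refer to Haar measure unless stated otherwise.

## 2. Moments and Freiman rank

Fix an integer $k\ge2$ and a finite set $S\subset\mathbb Z^d$. A *relation* in $S$ is an identity

$$a_1+\dots+a_k=b_1+\dots+b_k,\qquad a_i,b_i\in S.$$

A *Freiman isomorphism* is a bijection between two sets that preserves relations in both directions.

Let $V(S)$ be the real vector space of functions $\varphi:S\to\mathbb R$ satisfying $\sum\varphi(a_i)=\sum\varphi(b_i)$ for every relation. The *rank* of $A\subset S$ is the dimension of $V(S)|_A$. We call $A$ *independent* if its rank is $|A|$. Equivalently, the evaluations at the points of $A$ are linearly independent on $V(S)$.

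**Lemma 5.** If $A\subset S$ is a union of $t$ independent sets, then every polynomial $f$ with frequencies in $A$ satisfies

$$\|f\|_{2k}^{2k}\le(2kt)^{k-1}\|f\|_2^{2k}.$$

Rudin's inequality would give $(Ckt)^k$. Saving one factor of $t$ is what removes the logarithm from Theorem 1. The proof resembles the rank bounds for design matrices in [BDWY].

*Proof.* Let $f=\sum_{a\in A}x_a\chi_a$ maximize $\kappa=\|f\|_{2k}^{2k}$ subject to $\|f\|_2=1$. Since $\kappa$ is a sum over relations of products of coefficients and their conjugates, we may take all $x_a\ge0$. The Lagrange equations are

$$\int\chi_af^{k-1}\bar f^{\,k}=\kappa x_a\qquad(a\in A).\tag{3}$$

For $\varphi\in V(S)$ put $h=\sum_a\varphi(a)x_a\chi_a$. Summing over the relations in $A$, we have

$$\sum x_{a_1}\cdots x_{a_k}x_{b_1}\cdots x_{b_k}\;\varphi(a_1)\Big(\sum_i\varphi(a_i)-\sum_i\varphi(b_i)\Big)=0.$$

By (3), the terms containing $\varphi(a_1)^2$ add up to $\kappa\|h\|_2^2$. The identity therefore reads

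$$\kappa\|h\|_2^2+(k-1)\int h^2f^{k-2}\bar f^{\,k}-k\int|h|^2|f|^{2k-2}=0.$$

Consequently,

$$\kappa\|h\|_2^2\le2k\int|h|^2|f|^{2k-2}.\tag{4}$$

Let $A'=\{a:x_a>0\}$ have rank $r$. One of the $t$ independent sets contains at least $|A'|/t$ points of $A'$, so $r\ge|A'|/t$.

The polynomials $h$ have real coefficients and form a space of dimension $r$. Choose an orthonormal basis $h_1,\dots,h_r$ of this space. Bessel's inequality gives $\sum_i|h_i(z)|^2\le|A'|$ for every $z$. Summing (4) over the basis yields

$$\kappa r\le2k|A'|\int|f|^{2k-2}\le2k|A'|\,\kappa^{(k-2)/(k-1)}.$$

The last step is Jensen's inequality for the probability measure $|f|^2dz$. Hence $\kappa^{1/(k-1)}\le2kt$. ∎

## 3. Approximants with short descriptions

The next lemma is the $p$-norm perceptron algorithm [GLS]. Keeping one potential across all scales is the key idea of [BIK].

Consider complex $L_q$ on a finite measure space with finitely many points. Let $q\ge2$, let $q'$ be the dual exponent, and use the bilinear pairing $\langle x,u\rangle=\int xu$.

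**Lemma 6.** Let $Y$ be finite. For finitely many stages $j$, let $\lambda_j>0$, and let $\|u_{j,y}\|_q\le1$ for $y\in Y$. For every $x$ there are lists $R_j$, consisting of $n_j$ elements of $Y\times\{\pm1,\pm i\}$, and functions $G_j:Y\to\mathbb C$ such that

$$\max_y|\langle x,u_{j,y}\rangle-G_j(y)|\le\lambda_j,\qquad\sum_jn_j\lambda_j^2\le4q\|x\|_{q'}^2.$$

The function $G_j$ is determined by the data $R_i,\lambda_i,(u_{i,y})_y$ with $i\le j$.

*Proof.* Put $\Psi(\xi)=\frac12\|\xi\|_q^2$ and $\xi^*=\|\xi\|_q^{2-q}|\xi|^{q-2}\bar\xi$, with $0^*=0$. Differentiating twice and applying Hölder's inequality gives the standard estimate

$$\Psi(\xi+u)\le\Psi(\xi)+\operatorname{Re}\langle\xi^*,u\rangle+\tfrac{q-1}2\|u\|_q^2.$$

Start with $\xi=0$ and go through the stages in order. At stage $j$, suppose some $y$ has $|\langle x-\xi^*,u_{j,y}\rangle|>\lambda_j$. Choose $\zeta\in\{\pm1,\pm i\}$ with $\operatorname{Re}\zeta\langle x-\xi^*,u_{j,y}\rangle\ge\lambda_j/2$. Append $(y,\zeta)$ to $R_j$, and add $\zeta\lambda_ju_{j,y}/(2q)$ to $\xi$. When no such $y$ remains, set $G_j(y)=\langle\xi^*,u_{j,y}\rangle$.

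Each update raises $\operatorname{Re}\langle x,\xi\rangle-\Psi(\xi)$ by at least $\lambda_j^2/(8q)$. This quantity starts at $0$ and never exceeds $\frac12\|x\|_{q'}^2$. ∎

## 4. Containers for large spectra

In this section $H$ is a sufficiently large integer, $k\ge2$, and $1/H\le\tau\le1$. Call a Borel function $g$ on $\mathbb T^d$ *admissible* if $\|g\|_1\le1$ and $\|g\|_\infty:=\sup|g|\le H$. Write

$$\operatorname{Spec}_\tau(g)=\{a\in\mathbb Z^d:|\hat g(a)|\ge\tau\}.$$

**Lemma 7.** There is a collection of at most $\exp(Ck\tau^{-2}\log^2H)$ Freiman isomorphism classes with the following property. For every admissible $g$, some set $S\supset\operatorname{Spec}_\tau(g)$ with $|S|\le H^9$ belongs to one of these classes.

*Proof.* Let $\Gamma=\operatorname{Spec}_{H^{-4}}(g)$, $g_1=\sum_{a\in\Gamma}\hat g(a)\chi_a$ and $g_2=g-g_1$. Since $\|g\|_2^2\le H$ and $|\hat g|\le1$,

$$|\Gamma|\le H^9,\qquad\|g_2\|_\infty\le2H^9,\qquad\sum_a|\hat g_2(a)|^4\le H^{-7}.$$

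*A random model.* Put $P=H^{30k}$, $\eta=H^{-11k}$ and $q=\log H$. Let $Y_0\subset\mathbb T^2$ be the grid of mesh $1/(100P)$, and let $\|y\|$ denote the sup-distance from $y\in\mathbb T^2$ to $0$.

Choose $\alpha_0,\alpha_1,\alpha_2\in\mathbb T^d$ independently and uniformly. For $n\in\{0,\dots,P-1\}^2$ put $z_n=\alpha_0+n_1\alpha_1+n_2\alpha_2$. Define

$$\pi(a)=(a\cdot\alpha_1,a\cdot\alpha_2)\in\mathbb T^2,\qquad Th(y)=P^{-2}\sum_nh(z_n)e^{-2\pi in\cdot y}.$$

With positive probability, all of the following hold.

- (a) $\|\pi(b)\|>4k\eta$ for every nonzero $b\in k\Gamma-k\Gamma$, where $k\Gamma$ is the $k$-fold sumset.
- (b) $(P^{-2}\sum_n|g(z_n)|^{q'})^{1/q'}\le4e$.
- (c) $|Tg_2|\le\tau/100$ on $Y_0$.

Indeed, $\pi(b)$ is uniform for $b\ne0$, so (a) fails with probability at most $H^{18k}(8k\eta)^2<1/4$. Since $\|g\|_{q'}\le H^{1/q}=e$, Markov's inequality shows that (b) fails with probability at most $1/4$.

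For (c), expand

$$\sum_{y\in Y_0}|Tg_2(y)|^4=10^4P^{-6}\sum_{n+n'''=n'+n''}g_2(z_n)g_2(z_{n'''})\overline{g_2(z_{n'})g_2(z_{n''})}.$$

If $n,n',n''$ are not collinear, then $z_n,z_{n'},z_{n''}$ are independent and uniform, and the summand has expectation $\sum_a|\hat g_2(a)|^4$. There are at most $2P^5$ collinear triples. The total expectation is thus at most $10^4(H^{-7}+32H^{36}/P)\le CH^{-7}$. So (c) fails with probability at most $CH^{-3}<1/4$.

*Describing the model.* Fix a choice satisfying (a)–(c). Apply Lemma 6 with one stage, normalized counting measure, $x(n)=g(z_n)$ and $u_y(n)=e^{-2\pi in\cdot y}$. It gives $G$ with $|G-Tg|\le\tau/100$ on $Y_0$, determined by a list of length at most $C\tau^{-2}\log H$. Since $\log|Y_0|\le Ck\log H$, the set

$$Y=\{y\in Y_0:|G(y)|\ge\tau/2\}$$

has at most $\exp(Ck\tau^{-2}\log^2H)$ possible values. It remains to show that $Y$ determines the class of a suitable $S$.

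*Reading off the relations.* The geometric series gives $|T\chi_a(y)|\le(2P\|\pi(a)-y\|)^{-1}$. Hence the $a\in\Gamma$ with $\|\pi(a)-y\|>\eta$ contribute at most $H^9/(2P\eta)\le\tau/100$ to $|Tg_1(y)|$.

It follows that each $y\in Y$ lies within $\eta$ of $\pi(a(y))$ for some $a(y)\in\Gamma$. By (a), $a(y)$ is unique. Put $S=\{a(y):y\in Y\}\subset\Gamma$.

If $|\hat g(a)|\ge\tau$, take the grid point $y$ nearest to $\pi(a)$. Then $|T\chi_a(y)|\ge0.9$, so $|G(y)|\ge0.9\tau-0.03\tau$. Thus $a\in S$.

Finally, by (a), for $y_1,\dots,y_k,y_1',\dots,y_k'\in Y$ we have

$$\sum_ia(y_i)=\sum_ia(y_i')\iff\Big\|\sum_iy_i-\sum_iy_i'\Big\|\le2k\eta.$$

Taking $y_i=y_i'$ for $i\ge2$, this also tells us when $a(y)=a(y')$. Hence $Y$ determines $S$ up to Freiman isomorphism. ∎

**Proposition 8.** Let $Q\subset\mathbb Z^d$ be finite and nonempty. There is a family $\mathcal F(Q,k,\tau)$ of subsets of $Q$, each of size at most $H^9$, such that

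$$\log|\mathcal F(Q,k,\tau)|\le Ck\tau^{-2}(\log|Q|+\log^2H)$$

and the following holds. Suppose $g$ is admissible and $A\subset Q\cap\operatorname{Spec}_\tau(g)$ satisfies $\tau^2|A|\ge e^{-k}\|g\|_\infty$. Then some member of the family contains at least half of $A$.

Parseval's identity gives $\tau^2|A|\le\|g\|_\infty$, so $k$ measures how far $A$ is from saturating this bound. Chang's lemma [Ch] would have $\log\|g\|_\infty$ in place of $k$ in the coefficient of $\log|Q|$.

*Proof.* Take $S$ from Lemma 7, and compute ranks in $S$. Put $n=|A|$ and $r=\lceil100k\tau^{-2}\rceil$. Remove disjoint independent $r$-element sets from $A$ for as long as possible, and let $A'$ be their union. Then $A\setminus A'$ has rank less than $r$.

Suppose $|A'|>n/2$. Choose $f=\sum_{a\in A'}c_a\chi_a$ with $|c_a|=1$ and $\int g\bar f=\sum_{a\in A'}|\hat g(a)|$. Hölder's inequality and Lemma 5 give

$$\tau|A'|\le\|g\|_\infty^{1/(2k)}\|f\|_{2k}\le\|g\|_\infty^{1/(2k)}(2kn/r)^{(k-1)/(2k)}|A'|^{1/2}.$$

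Dividing by $|A'|^{1/2}$ and squaring, we get

$$\frac{\tau^2n}2\le e(\tau^2n)^{1/k}\Big(\frac{\tau^2n}{50}\Big)^{1-1/k}\le\frac e{\sqrt{50}}\,\tau^2n,$$

which is false. Thus $|A\setminus A'|\ge n/2$.

Fix in advance a representative of each class. Let $S_0$ represent the class of $S$, and let $\phi:S_0\to S$ be a Freiman isomorphism. Let $I$ be a maximal independent subset of $\phi^{-1}(A\setminus A')$. Let $\bar I$ consist of the points of $S_0$ whose evaluations on $V(S_0)$ are linear combinations of the evaluations at $I$. Then $Q\cap\phi(\bar I)$ contains $A\setminus A'$.

Each of the $d$ coordinates of $\phi$ belongs to $V(S_0)$, so $\phi|_I$ determines $\phi|_{\bar I}$. (This is the step that fails for the Walsh system.) Since $|I|<r$ and $\phi(I)\subset Q$, each class gives rise to at most $(1+H^9|Q|)^r$ sets $Q\cap\phi(\bar I)$. Take all these sets as the family. ∎

## 5. Decomposing a sparse polynomial

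For Corollary 3 we need weighted sparsity in the sense of [RW], so we prove a slightly stronger theorem.

**Theorem 1′.** Work in setting (D) or (T), where in (T) the set $Q$ may be infinite. Let $w:Q\to[1,\infty)$ and $\Lambda\ge2$ satisfy

$$\sum_{a\in Q}(2w(a))^{-\Lambda}\le1.\tag{5}$$

Redefine $\Sigma_s$ by the condition $\sum_{a:x_a\ne0}w(a)^2\le s$. Then Theorem 1 holds with $\log N$ replaced by $\Lambda$.

Theorem 1 is the case $w=1$, $\Lambda=2+\log_2N$.

By increasing $s$ we may assume $s=4^J$. We discard the frequencies with $w(a)>\sqrt s$, which makes $Q$ finite. Put

$$\ell=\lceil\log m\rceil,\qquad H=m^6,\qquad\mathcal L=\Lambda+\log(1/\delta)+\ell^2,\qquad\theta_j=4^{-j}s.$$

Since $m/\log^2m$ is eventually increasing, the hypothesis with a large enough constant implies that $m$ is large and

$$m\ge\varepsilon^{-2}\log^2(1/\varepsilon)\,s\mathcal L.\tag{6}$$

In particular $m\ge\max(s\mathcal L,\varepsilon^{-2})$ and $J+1\le\ell$. It suffices to deduce (1) from (6) with $C\varepsilon$ in place of $\varepsilon$.

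Write $\|h\|_w=\sum_a|\hat h(a)|w(a)$. For $f\in\Sigma_s$ we have $\|f\|_\infty\le\|f\|_w\le\sqrt s\|f\|_2$.

Let $Q_i=\{a\in Q:w(a)\le2^i\}$. By (5), $|Q_i|\le2^{(i+1)\Lambda}$. We call the following sets *containers*:

- singletons in $Q_i$, with *cost* $i+1$;
- members of $\mathcal F(Q_i,k,\tau)$, where $\tau\in\{1,\frac12,\frac14,\dots\}$ and $\tau\ge1/H$, with cost $(i+1)k\tau^{-2}$.

Costs are positive integers. By Proposition 8, there are at most $e^{Ct\mathcal L}$ containers of cost $t$.

Let $\mathcal U_t$ be the family of unions of containers of total cost at most $t$. An integer $t$ has at most $2^t$ compositions, so

$$|\mathcal U_t|\le e^{Ct\mathcal L},\qquad|U|\le tH^9\quad(U\in\mathcal U_t).\tag{7}$$

For $1\le\theta\le s$, call $A\subset Q$ *$\theta$-regular* if

$$|A\cap\operatorname{Spec}_\tau(g)|\le k\theta\tau^{-2}$$

for all $\tau\in\{1,\frac12,\dots\}$, all integers $2\le k\le4\ell$, and all $g$ with $\|g\|_1\le1$ and $\|g\|_\infty\le\theta e^k$. For $\theta<1$, only the empty set is called $\theta$-regular.

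Subsets of regular sets are regular. For regular $A$ and $g,k$ as above,

$$\sum_{a\in A}|\hat g(a)|\le\int_0^\infty\min\big(|A|,4k\theta\tau^{-2}\big)\,d\tau=4\sqrt{k\theta|A|}.\tag{8}$$

**Lemma 9.** Let $A\subset Q_i$, $|A|\le s$ and $0<\theta\le s$. There are $t\ge0$ and $U\in\mathcal U_t$ such that $A\setminus U$ is $\theta$-regular and $\theta t\le2(i+1)|A\cap U|$.

*Proof.* If $\theta<1$, cover $A$ by singletons. Otherwise, suppose that $g,k,\tau$ violate regularity. Then $\tau^{-2}\le s$, the function $g$ is admissible, and

$$\tau^2|A\cap\operatorname{Spec}_\tau(g)|\ge\theta\ge e^{-k}\|g\|_\infty.$$

By Proposition 8, a container of cost $(i+1)k\tau^{-2}$ covers at least $k\theta\tau^{-2}/2$ points of $A$. Remove all points it covers and repeat. ∎

**Proposition 10.** Let $f=\sum x_a\chi_a\in\Sigma_s$ and $\|f\|_2=1$. There are sets $W_0\subset\dots\subset W_{J+1}$ with $W_j\in\mathcal U_{T_j}$ and $W_{J+1}\supset\operatorname{supp}x$, and numbers $\sigma_0,\dots,\sigma_J\ge(2\ell)^{-1/2}$, such that

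$$\sum_j\theta_jT_j\le Cs,\qquad\sum_j\sigma_j^2\le1.\tag{9}$$

Moreover, for $0\le j\le J$ the polynomial $f_j=\sum_{a\in W_{j+1}\setminus W_j}x_a\chi_a$ satisfies

$$\mu\big(|f_j|>50\sigma_j\sqrt{k\theta_j}\big)\le e^{-k}/\theta_j\qquad(k=2,\dots,3\ell).\tag{10}$$

*Proof.* Partition $\operatorname{supp}x$ into $A_0,\dots,A_J$. Put $a$ in $A_i$ when $i$ is the least nonnegative integer with $\max(w(a),\sqrt s|x_a|)\le2^i$. Then $4^i\le4(w(a)^2+s|x_a|^2)$, so

$$\sum_i4^i|A_i|\le8s.$$

Start with $W_{-1}=\emptyset$. For $j=0,\dots,J+1$ and each $i$, apply Lemma 9 to $A_i\setminus W_{j-1}$ with $\theta=2^{-i}\theta_j$, obtaining $U_{ij}\in\mathcal U_{t_{ij}}$. Set

$$W_j=W_{j-1}\cup\bigcup_iU_{ij},\qquad T_j=\sum_i\sum_{j'\le j}t_{ij'}.$$

Since $\theta_{J+1}<1$, the set $W_{J+1}$ contains the support. Each frequency is removed once, so

$$\sum_j\theta_jT_j\le\frac43\sum_{i,j}\theta_jt_{ij}\le\frac83\sum_i(i+1)2^i|A_i|\le22s.$$

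The set $A_{ij}=A_i\cap(W_{j+1}\setminus W_j)$ is $2^{-i}\theta_j$-regular. Define

$$\sigma_j^2=\frac1{16s}\sum_i4^i|A_{ij}|+\frac1{2(J+1)}.$$

Then (9) holds.

Suppose $\|g\|_1\le1$ and $\|g\|_\infty\le\theta_je^k$, where $2\le k\le3\ell$. Apply (8) to $A_{ij}$ with $k+i\le4\ell$ in place of $k$. By Cauchy–Schwarz,

$$
\sum_a|\hat f_j(a)||\hat g(a)|\le\sum_i\frac{2^i}{\sqrt s}\cdot4\sqrt{(k+i)2^{-i}\theta_j|A_{ij}|}\le16\sigma_j\sqrt{(2k+2)\theta_j}\le28\sigma_j\sqrt{k\theta_j}.\tag{11}
$$

Let $B$ be the set in (10), and suppose $\mu(B)>e^{-k}/\theta_j$. Put $g_0=1_Bf_j/(|f_j|\mu(B))$.

In (T), take $g=g_0$. In (D), extend $g_0$ to a function $g$ that is constant on the intervals of length $1/N$ centred at the grid points. This multiplies the coefficient at $a\in Q$ by $\sin(\pi a/N)/(\pi a/N)\ge2/\pi$.

In both cases (11) applies and gives

$$50\sigma_j\sqrt{k\theta_j}<\int\bar f_jg_0\,d\mu\le14\pi\,\sigma_j\sqrt{k\theta_j},$$

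a contradiction. ∎

By (7) and (9), $|W_j|\le H^{10}=m^{60}$. Hence the vector $e^{-1}(1_{W_j}(a)\chi_a(z))_{a\in Q}$ has $\ell_q$ norm at most $1$ for $q=60\ell$. We use these vectors in Lemma 6 below, paired with $e$ times a coefficient vector.

## 6. Proof of Theorem 1′

### Step 1. A finite pool of points

Draw $m^{10}$ independent points with law $\mu$, and let $\nu$ be their empirical measure. Choose $m$ of their indices uniformly without replacement, and let $\nu_m$ be the empirical measure of the chosen points. These $m$ points are independent with law $\mu$. We write $\nu\psi$ for $\int\psi\,d\nu$.

With probability at least $1-\delta/2$,

$$\big|\nu(|h|>u)-\mu(|h|>u)\big|\le m^{-3}\qquad(h\in\Sigma_s,\ u\ge0).\tag{12}$$

Indeed, there are at most $(4\sqrt s)^{\Lambda s}$ supports. For each support, $|h|^2-u^2$ lies in a real vector space of dimension at most $s^2+1$. By Sauer's lemma, the sets in (12) therefore have at most $e^{Cm^2}$ traces on $m^{10}$ points. The Vapnik–Chervonenkis inequality [DGL, Theorem 12.5] bounds the failure probability by $8e^{Cm^2}e^{-m^4/32}\le\delta/2$.

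Fix a pool satisfying (12). From now on all functions are restricted to it. Hoeffding's comparison of sampling with and without replacement [Ho, Theorem 4] gives, for every real $\psi$,

$$\mathbb E\,e^{m\nu_m\psi}\le(\nu e^\psi)^m\le e^{m\nu(e^\psi-1)}.$$

Below we describe certain functions $\psi$ by binary strings. The decoding rules depend on the pool, but not on $f$ or on the chosen indices. There are $2^L$ strings of length $L$. By Markov's inequality and a union bound, with probability at least $1-\delta/2$,

$$\nu_m\psi\le\nu(e^\psi-1)+\frac{2L+\log(2/\delta)}m\tag{13}$$

for all $L\ge1$ and all $\psi$ with a description of length at most $L$. Assume this event. The rest of the proof is deterministic.

A member of $\mathcal U_t$ can be described with $C(t+1)\mathcal L$ bits. A list of length $n$ from Lemma 6, with $Y$ the pool, can be described with $C(n+1)\ell$ bits. Both counts include delimiters.

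### Step 2. Very rare values

**Claim.** If $h\in\Sigma_s$ and $\nu(|h|>u)\le2m^{-3}$, then

$$\nu_m\big(|h|^21_{|h|>4u}\big)\le C\|h\|_w^2\,\mathcal L/m.\tag{14}$$

Normalize $\|h\|_w=1$, so that $|h|\le1$. Apply Lemma 6 in $\ell_\Lambda(Q)$ with

$$x=(2w(a)\hat h(a))_a,\qquad u_{i,y}=(\chi_a(y)/(2w(a)))_a,\qquad\lambda_i=2^{-i-2}\quad(1\le i\le\ell).$$

This is permitted by (5), and it gives $\sum_in_i4^{-i}\le C\Lambda$. The sets $S_i=\{|G_i|>3\lambda_i\}$ satisfy

$$\{|h|>2^{-i}\}\subset S_i\subset\{|h|>2^{-i-1}\}.$$

Suppose some point has both $|h|>4u$ and $2^{-i}<|h|\le2^{1-i}$. Then $2^{-i-1}>u$, so $\nu(S_i)\le2m^{-3}$. For such $i$, (13) with $\psi=\ell1_{S_i}$ gives

$$m\,\nu_m(S_i)\le C\big(i+n_1+\dots+n_i+\log(1/\delta)\big).$$

Multiplying by $4^{1-i}$ and summing over these $i$ gives at most $C\mathcal L$. The values $|h|\le2^{-\ell}$ contribute at most $1/m$ to (14). This proves the claim.

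### Step 3. A small envelope for large values

Fix $f\in\Sigma_s$ with $\|f\|_2=1$, and apply Proposition 10. For $0\le j\le J$ put

$$h=\frac{f_j}{50\sigma_j\sqrt{\theta_j}},\qquad k_j=\Big\lceil4\log\frac1{\varepsilon\sigma_j}\Big\rceil,\qquad u=\sqrt{3\ell}.$$

Then $2\le k_j\le3\ell$. By (10) and (12),

$$\nu(|h|^2>k)\le e^{-k}/\theta_j+m^{-3}\qquad(k=2,\dots,3\ell).\tag{15}$$

In particular, $\nu(|h|>u)\le2m^{-3}$.

Apply Lemma 6 with one stage, the vectors associated with $W_{j+1}$, and $q=60\ell$. It gives $G$ with $|G-h|\le1$ from a list of length at most $C\ell\|h\|_w^2$. The function

$$\psi=\tfrac1{50}|G|^2\,1_{\{1+\sqrt{k_j}<|G|\le4u+1\}}$$

is determined by $W_{j+1}$, this list and $k_j$. Its description has length at most $C(T_{j+1}+1+\|h\|_w^2)\mathcal L$.

Where $\psi>0$ we have $|h|^2>k_j$ and $\psi\le\frac12\min(|h|^2,3\ell)$. Hence

$$\nu(e^\psi-1)\le\sum_{k=k_j}^{3\ell}e^{(k+1)/2}\big(e^{-k}/\theta_j+m^{-3}\big)\le C\big(\varepsilon^2\sigma_j^2/\theta_j+1/m\big).$$

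On the set $\{2+\sqrt{k_j}<|h|\le4u\}$ we have $|h|^2\le200\psi$. Combining (13) and (14), we obtain

$$\nu_m\big(|h|^21_{|h|>2+\sqrt{k_j}}\big)\le C\frac{\varepsilon^2\sigma_j^2}{\theta_j}+C\big(T_{j+1}+1+\|h\|_w^2\big)\frac{\mathcal L}m.\tag{16}$$

The same bound holds for $\nu$, directly from (15) and $|h|\le\|h\|_w$.

Since $\sigma_j\le1$, there is $M=C\sqrt{\log(1/\varepsilon)}\ge1$, independent of $f$ and $j$, with $50\sigma_j(2+\sqrt{k_j})\le M$. Define

$$E=\sum_{j=0}^J|f_j|\,1_{|f_j|>M\sqrt{\theta_j}}.$$

By (16), in both $L_2(\nu)$ and $L_2(\nu_m)$,

$$\|E\|\le C\varepsilon\sum_j\sigma_j^2+C\sqrt{\frac{\mathcal L}m}\sum_j\Big(\sigma_j\sqrt{\theta_j(T_{j+1}+1)}+\|f_j\|_w\Big)\le C\varepsilon.\tag{17}$$

The last step uses Cauchy–Schwarz, (9), (6) and $\sum_j\|f_j\|_w\le\sqrt s$.

### Step 4. Approximation at all scales

Put $\lambda_j=3M\sqrt{\theta_j}$, and fix $J'\ge J+1$ with $\lambda_{J'}\le\varepsilon$. For $j>J+1$ set $W_j=W_{J+1}$ and $T_j=T_{J+1}$. Then (9) still holds.

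The polynomial $F_j=\sum_{a\in W_j}x_a\chi_a$ satisfies

$$|f-F_j|\le\sum_{j\le i\le J}|f_i|\le2M\sqrt{\theta_j}+E.$$

Apply Lemma 6 with $q=60\ell$. At stage $j$ use the vectors associated with $W_j$ and accuracy $\sqrt{\theta_j}$. We obtain functions $G_j$ with

$$|f-G_j|\le\lambda_j+E,\qquad\sum_jn_j\theta_j\le C\ell s.\tag{18}$$

The tuple $(G_0,\dots,G_j)$ has a description of length at most

$$L_j=C\sum_{i\le j}\big((T_i+1)\mathcal L+\ell n_i\big).$$

Summing geometric series and using (9) and (18) gives

$$\sum_j\lambda_j^2L_j\le CM^2s\mathcal L.\tag{19}$$

### Step 5. Chaining

Define functions $0=v_{-1}\le v_0\le\dots\le v_{J'}=:v$ pointwise as follows.

- If $v_{j-1}>\lambda_j/\varepsilon$, call the point *frozen* at step $j$ and put $v_j=v_{j-1}$.
- Otherwise, let $v_j$ be the point of $[v_{j-1},v_{j-1}+2\lambda_j]$ nearest to $|G_j|-\lambda_j$.

A frozen point stays frozen. Induction using (18) shows that $v_j\le|f|+E$ everywhere. It also shows that $v_j\ge|f|-E-2\lambda_j$ at points not frozen at step $j$; here we use $|f|\le\lambda_0$ and $\lambda_{j-1}=2\lambda_j$.

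If a point is first frozen at step $j$, then $v=v_{j-1}\ge|f|-E-4\lambda_j$ and $\lambda_j<\varepsilon v$. So in all cases

$$v\le|f|+E,\qquad\big||f|-v\big|\le E+4\varepsilon v+2\varepsilon.\tag{20}$$

Let $\Delta_j=v_j^2-v_{j-1}^2$, so that $0\le\Delta_j\le4\lambda_jv_j$. Where $\Delta_j\ne0$ we have $v_j\le2\lambda_j/\varepsilon$. We claim that

$$\Delta_j\le8\lambda_j^2/\varepsilon,\qquad\sum_j\Delta_j^2/\lambda_j^2\le C\log(1/\varepsilon)\,v^2.\tag{21}$$

The first bound is immediate. For the second, the indices with $v_j\le\lambda_j$ contribute at most $4\sum_j\Delta_j=4v^2$. Since $v_j/\lambda_j$ at least doubles at each step, there are $O(\log(1/\varepsilon))$ indices with $1<v_j/\lambda_j\le2/\varepsilon$. Each contributes at most $16v^2$.

Put $\gamma=\varepsilon/(12\log(1/\varepsilon))$ and apply (13) to $\psi=\pm\gamma\Delta_j/\lambda_j^2$. Here $|\psi|\le1$, so $e^\psi-1\le\psi+\psi^2$. Therefore

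$$|\nu_m\Delta_j-\nu\Delta_j|\le\gamma\,\frac{\nu(\Delta_j^2)}{\lambda_j^2}+C\,\frac{\lambda_j^2L_j}{\gamma m}.$$

Sum over $j$ and use (21), (19) and (6):

$$|\nu_m(v^2)-\nu(v^2)|\le C\varepsilon\,\nu(v^2)+C\varepsilon.\tag{22}$$

Since $|f|^2\le s$, integrating (12) gives $|\nu(|f|^2)-1|\le sm^{-3}\le\varepsilon$. By (17) and (20), $\nu(v^2)=1+O(\varepsilon)$. By (22), $\nu_m(v^2)=1+O(\varepsilon)$. A second use of (17) and (20) gives

$$\nu_m(|f|^2)=1+O(\varepsilon).$$

This proves Theorem 1′, and with it Theorem 1 and Corollary 2. ∎

## 7. The remaining proofs

### Proof of Corollary 3

Constants now depend on $r$ and $\beta$.

*Upper bound.* Put $\gamma=\min(1,r\beta/4)$, $w=2^{\gamma j}$ on $I_j$, and $\Lambda=2d/\gamma$. Since $|I_j|\le2^{(j+1)d}$, condition (5) holds.

Let $s=cm/d$ with $c$ small. If $s<1$, the bound follows from boundedness of the class. Otherwise, since $\log^2m\le d$, Theorem 1′ gives $m$ points satisfying (1) with $\varepsilon=1/2$ on the weighted set $\Sigma_s$.

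Recover by choosing any member of the class consistent with the data. The error $f=\sum x_a\chi_a$ vanishes at the points and satisfies

$$\sum_a|x_a|^\beta w(a)^2\le K:=2\sum_{j\ge0}2^{-rj\beta/2}.$$

Define $t$ by $Kt^{-\beta}=s$. The part $f_0$ of $f$ with $|x_a|>t$ belongs to $\Sigma_s$.

For $i\ge1$ let $B_i=\{a:2^{-i}t<|x_a|\le2^{1-i}t\}$ and $\omega_i=\sum_{a\in B_i}w(a)^2$. Then

$$\sum_i2^{-i}\omega_i\le\sum_i2^{-i\beta}\omega_i\le s.$$

Starting from singletons, merge blocks of $B_i$ as long as the merged block has $\sum w^2\le s$. This leaves at most $1+2\omega_i/s$ blocks, each a singleton or with $\sum w^2\le s$. The part of $f$ on one block has both continuous and discrete $L_2$ norm at most $C2^{-i}t\sqrt s$.

Hence both norms of $f-f_0$ are at most $Ct\sqrt s$. Since $f$ vanishes at the points, (1) gives $\|f_0\|_2\le Ct\sqrt s$. Thus $\|f\|_2\le Cs^{1/2-1/\beta}$, as required.

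*Lower bound.* The class contains $2^{-r}$ times the real $\ell_\beta$ ball on the $n=3^d-1$ frequencies of $I_1$. Any $m$ samples give at most $2m<n$ real linear measurements. By the Gelfand width estimate of [FPRU], recovery of the unit $\ell_\beta$ ball from these measurements has $\ell_2$ error at least

$$c\min\Big(1,\frac{1+\log(n/(2m))}{2m}\Big)^{1/\beta-1/2}\ge c\,(d/m)^{1/\beta-1/2}.\qquad∎$$

### Proof of Proposition 4

Let $q=\sqrt N$ and $m=\lfloor cs\log s\log N\rfloor$, with $c$ small. Keep each row of the $q\times q$ Walsh matrix independently with probability $2m/q$. By [BLLMR], the kept rows annihilate a nonzero $s$-sparse vector with probability $1-o(1)$. This property passes to subsets of rows. Hence a uniformly random set of any prescribed size at most $m$ has it with probability at least $1/2$.

Index the rows of the new matrix by $\mathbb F_q^2$. Take $q+1$ pairwise nonproportional linear forms $L$ on $\mathbb F_q^2$. For each $L$, independently choose a uniformly random bijection $\pi_L$ from $\mathbb F_q$ to the row indices of the Walsh matrix.

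As columns, take the constant function and all functions $\chi\circ\pi_L\circ L$, where $\chi$ is a nonconstant Walsh column. Any two of the forms are independent under the uniform measure on $\mathbb F_q^2$. These $1+(q+1)(q-1)=N$ sign vectors are therefore orthogonal.

Fix a set $X$ of $m$ rows. The sets $\pi_L(L(X))$ are independent uniformly random sets of prescribed sizes at most $m$. So $X$ annihilates no nonzero $s$-sparse vector with probability at most $2^{-q-1}$. Since $s\le N^{1/3}$, we have $N^m2^{-q-1}<1$ for large $N$. A union bound over $X$ finishes the proof. ∎

## References

- [Ba] A. S. Bandeira, *Ten Lectures and Forty-Two Open Problems in the Mathematics of Data Science*, MIT lecture notes, 2015.
- [BDWY] B. Barak, Z. Dvir, A. Wigderson, A. Yehudayoff, Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes, *Proc. STOC*, 2011.
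- [BIK] W. Burstein, A. Iosevich, B. Krause, Fourier ratio and restricted isometry via entropic descent, arXiv:2609.22568, 2026.
- [BLLMR] J. Błasiok, P. Lopatto, K. Luh, J. Marcinek, S. Rao, An improved lower bound for sparse reconstruction from subsampled Walsh matrices, *Discrete Analysis*, 2023.
- [Bo] J. Bourgain, An improved estimate in the restricted isometry problem, *Lecture Notes in Math.* 2116 (2014), 65–70.
- [CGV] M. Cheraghchi, V. Guruswami, A. Velingker, Restricted isometry of Fourier matrices and list decodability of random linear codes, *SIAM J. Comput.* 42 (2013).
- [Ch] M.-C. Chang, A polynomial bound in Freiman's theorem, *Duke Math. J.* 113 (2002).
- [CT] E. Candès, T. Tao, Near-optimal signal recovery from random projections: universal encoding strategies?, *IEEE Trans. Inform. Theory* 52 (2006).
- [DGL] L. Devroye, L. Györfi, G. Lugosi, *A Probabilistic Theory of Pattern Recognition*, Springer, 1996.
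- [DT] F. Dai, V. Temlyakov, Random points are good for universal discretization, *J. Math. Anal. Appl.* 529 (2024), 127570.
- [FPRU] S. Foucart, A. Pajor, H. Rauhut, T. Ullrich, The Gelfand widths of $\ell_p$-balls for $0<p\le1$, *J. Complexity* 26 (2010).
- [FR] S. Foucart, H. Rauhut, *A Mathematical Introduction to Compressive Sensing*, Birkhäuser, 2013.
- [G] B. Green, Counting sets with small sumset, and the clique number of random Cayley graphs, *Combinatorica* 25 (2005).
- [GLS] A. Grove, N. Littlestone, D. Schuurmans, General convergence results for linear discriminant updates, *Machine Learning* 43 (2001).
- [Ho] W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963).
- [HR] I. Haviv, O. Regev, The restricted isometry property of subsampled Fourier matrices, *Lecture Notes in Math.* 2169 (2017), 163–179.
- [RV] M. Rudelson, R. Vershynin, On sparse reconstruction from Fourier and Gaussian measurements, *Comm. Pure Appl. Math.* 61 (2008), 1025–1045.
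- [RW] H. Rauhut, R. Ward, Interpolation via weighted $\ell_1$ minimization, *Appl. Comput. Harmon. Anal.* 40 (2016).
- [T] V. Temlyakov, Sparse sampling recovery in integral norms on some function classes, arXiv preprint, January 2024.
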